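# On fully dualizable $\mathbb E_n$-algebras in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the $(n+1)$-dualizable objects in the higher Morita category of $\mathbb E_n$-algebras in chain complexes of characteristic zero. For every $n\ge 2$ they are exactly the finite étale algebras. As a corollary, the higher Brauer groups of a connective rational ring spectrum vanish. The proof transports the handle conditions of Scheimbauer–Steffens–Stewart to commutative algebra, using pointless factorization algebras on a marked plane.

We also solve the problem for $\mathbb Z/2$-graded complexes. There the answer changes for $n=2$: the invertible $\mathbb E_2$-algebras are the derived critical loci of isolated hypersurface singularities.

## 1. Introduction

This paper determines the fully dualizable and the invertible objects of the Morita $(\infty,n+1)$-category $\mathsf{Mor}_n(\mathcal C)$ of $\mathbb E_n$-algebras [Lu, Ha], for $n\geq 2$ and $\mathcal C$ a category of chain complexes in characteristic zero.

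Every $\mathbb E_n$-algebra is $n$-dualizable [GS]. By the Cobordism Hypothesis, the associated framed field theory extends to $(n+1)$-manifolds exactly when the algebra is $(n+1)$-dualizable. Lurie conjectured a criterion for this, with one condition for each index of handle. It was proved for $n=2$ by Brochier–Jordan–Safronov–Snyder [BJSS], and in general by Scheimbauer–Steffens–Stewart [SSS] and Bustillo Vazquez [BV]. These papers also give a criterion for invertibility.

They leave open which algebras satisfy the criteria. For $n=1$ there are many. The 2-dualizable objects are the smooth and proper dg algebras, and the invertible ones are the derived Azumaya algebras, whose Morita classes are computed by étale cohomology [To, AG]. For larger $n$, the Morita classes of invertible objects form Haugseng's higher Brauer groups [Ha]. The closest result we know of is due to Scheimbauer–Van Dyke [SV], who show that an invertible *commutative* algebra is trivial. We assume neither commutativity nor connectivity.

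### 1.1. Main results and applications to topological field theories

**Theorem A** (Theorem 4.2.2). *Let $R$ be a connective $\mathbb E_\infty$-algebra over $\mathbb Q$, for example a field of characteristic zero, and let $n\ge2$. For an $\mathbb E_n$-algebra $A$ in $\mathsf{Mod}_R$ the following are equivalent.*

1. *$A$ is $(n+1)$-dualizable in $\mathsf{Mor}_n(\mathsf{Mod}_R)$.*
2. *The underlying associative algebra of $A$ is smooth and proper.*
3. *$A$ is a finite étale $R$-algebra.*

Thus, assuming the Cobordism Hypothesis, every fully extended framed $(n+1)$-dimensional theory valued in $\mathsf{Mor}_n(\mathsf{Mod}_{\mathbb C})$ with $n\geq2$ is a finite sum of trivial theories.

**Corollary A** (Corollary 4.2.3). *For $R$ and $n$ as above, $R$ is the only invertible $\mathbb E_n$-algebra over $R$. In particular the higher Brauer group $\mathrm{Br}_n(R)$ vanishes.*

We deduce these results from their $\mathbb Z/2$-graded version, where there are more examples. Let $k$ be algebraically closed of characteristic zero. Let $W\in k[[x_1,\dots,x_e]]$ vanish to order at least three and have finite-dimensional Jacobian ring. Consider the Gerstenhaber algebra of polyvector fields
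$$P_W=k[[x_1,\dots,x_e]]\otimes\Lambda(\xi_1,\dots,\xi_e),\qquad \{x_i,\xi_j\}=\delta_{ij},\qquad d=\{W,-\}.$$
Its cohomology is the Jacobian ring. Formality of the little disks operad turns it into an $\mathbb E_2$-algebra $A_W$. The case $e=0$ gives $k$.

**Theorem B** (Theorem 3.0.1 and Corollary 4.1.1). *An $\mathbb E_2$-algebra in $\mathbb Z/2$-graded complexes over $k$ is 3-dualizable if and only if it is a finite product of algebras $A_W$. It is invertible if and only if it is a single $A_W$. For $n\ge3$, the $(n+1)$-dualizable $\mathbb E_n$-algebras are the finite products of copies of $k$.*

### 1.2. An example: matrix factorizations

One can see directly that non-étale examples must exist. The category $\mathrm{MF}(W)$ of matrix factorizations is smooth and proper, and its category of endofunctors is $\mathrm{MF}(W(x)-W(y))$ [Dy]. The latter is generated by any nonzero object [Tak], in particular by the identity functor. Hence the Hochschild cochains of $\mathrm{MF}(W)$ form a smooth and proper $\mathbb E_2$-algebra whose cohomology is the Jacobian ring. We expect this algebra to be $A_W$, but we neither prove nor use that.

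### 1.3. Strategy of proof

The central idea of [SSS] is that the duality data of $A$ are handles, and that each handle can be tested on an underlying ordinary bimodule. For $n=2$ these bimodules are $A$ itself, acted on through the sides of a square or through an annulus.

Formality replaces $A$ by a Gerstenhaber algebra $P$. The difficulty is that this changes the underlying associative algebra. For instance, $A_W$ is smooth, whereas the artinian ring $P_W$ is not. So the condition for the 1-handle does not carry over to $P$.

What does carry over is the factorization homology of a plane with marked points. We label the points by modules without pointings, as in the pointless factorization algebras of Karlsson and Scheimbauer used in [SSS]. We also let the framing wind around them. This allows the dual $A^\vee$ of the disk to be used as a label.

### 1.4. Outline of the proofs

Let $U$ be the Gerstenhaber counterpart of the annulus algebra, and choose an augmentation of the commutative algebra $P$. The proof studies the complex $N=k\otimes_PU\otimes_Pk$ in three steps.

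1. *A growth argument* shows that $N$ has nonzero finite-dimensional cohomology (Proposition 3.1.3). It uses smoothness of $A$ and an idea of Deligne [De].
2. *A Lie-theoretic argument* computes $N$ from the homotopy Lie algebra of $P$. It follows that the cotangent space of $P$ is finite-dimensional (Proposition 3.2.3). This step is inspired by the study of central elements in rational homotopy theory [FHT].
3. *A completion argument* shows that $P$ is a complete intersection with nondegenerate bracket (Proposition 3.3.2). A formal Darboux theorem, analogous to that of [BBJ], then produces $W$.

For the converse we check invertibility of $A_W$ handle by handle. Theorem A follows because the generators and relations of $P_W$ admit no compatible integer degrees.

### 1.5. A comment on other coefficients

Characteristic zero is used throughout, and we make no claim in positive or mixed characteristic. We also do not determine the Morita classes of the algebras $A_W$.

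### 1.6. Conventions and notation

1. Until Section 4.2, $k$ is algebraically closed of characteristic zero and complexes are $\mathbb Z/2$-graded. Equivalently, they are modules over $k[u^{\pm1}]$ with $u$ of degree two. We write $\Pi$ for the parity shift and $M^\vee$ for the linear dual.
2. We write $|M|$ for the total dimension of $H(M)$, and call $M$ *finite* if $|M|<\infty$.
3. Commutative algebras, Lie algebras and groups are meant in the super sense. Formulas are written for even elements and extend by the Koszul rule.
4. Tensor products are derived. We pass between operadic algebras and their strict models by [Hi]. A *cell algebra* is one built by freely attaching a well-ordered set of generators.

## 2. Handles, marked points and formality

In this section we recall the dualizability criterion and set up the comparison with Gerstenhaber algebras.

### 2.1. Recollection of the handle conditions

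For an $\mathbb E_n$-algebra $A$ and $0\le i\le n$, put
$$A^{(i)}=\int_{S^{i-1}\times\mathbb R^{n-i+1}}A,\qquad Z_i(A)=\mathrm{End}_{A^{(i)}}(A).$$

**Theorem 2.1.1** ([SSS, Theorem A and Corollary A]). *Let $\mathcal C$ be presentably symmetric monoidal. An $\mathbb E_n$-algebra $A$ in $\mathcal C$ is $(n+1)$-dualizable if and only if $A$ is a dualizable $A^{(i)}$-module for all $0\le i\le n$. It is invertible if and only if, in addition, all the canonical maps $A^{(i)}\to Z_{n-i}(A)$ are equivalences.*

The conditions for $i=0$ and $i=1$ say that $A$ is proper and smooth. This theorem is all we need about the Morita category.

**Remark 2.1.2.** Let $n\geq2$. Idempotents in cohomology split an $\mathbb E_n$-algebra as a product. Factorization homology over a connected manifold preserves such products. Hence each dualizability condition holds for a finite product if and only if it holds for the factors. A proper algebra is a finite product of *local* ones, meaning algebras whose cohomology ring is local.

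### 2.2. Modules at a marked point

Let $A$ be an $\mathbb E_2$-algebra.

**Construction 2.2.1.** For an even integer $j$, frame $\mathbb C^\times$ by the direction of the vector field $z^j\partial_z$. Let $B_j$ be the factorization homology of $A$ over this framed annulus. It is an algebra under radial stacking. A *module of index $j$* is a left $B_j$-module. Such a module extends $A$ to a pointless factorization algebra on the marked plane $(\mathbb C,0)$.

We have $B_0=A^{(2)}$, so $A$ is a module of index $0$. Inversion gives $B_j^{\rm op}\simeq B_{2-j}$, so $A^\vee$ is a module of index $2$.

Place modules $M'$ and $M''$ of indices $i$ and $j$ at two points of the real line. The factorization homology of the resulting marked plane is a module of index $i+j$. By excision [AF], its underlying complex is a relative tensor product, and we denote it by $M'\otimes_AM''$. For $i=j=0$ it lifts the product of the monoidal $\infty$-category of left $A$-modules; see [HA, §5.1.4] and [Fr].

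**Lemma 2.2.2.** *Suppose that $A$ is smooth and proper.*

1. *Each $B_j$ is finite. There is a constant $c\geq1$ such that $|M'\otimes_AM''|\le c\,|M'|\,|M''|$ for all finite $M'$ and $M''$.*
2. *There is a module $M$ of index $-2$ with $A^\vee\otimes_AM\simeq B_0$.*
3. *If $X$ and $Y$ are finite $A$-modules with $X\otimes_AY\simeq0$, then $\mathrm{Hom}_A(Y,X)\simeq0$. In particular $X\otimes_AX\simeq0$ implies $X\simeq0$.*

*Proof.* (1) The bimodule $A$ is a retract of a bimodule with finitely many cells, say $c$ of them. Both $B_j$ and $M'\otimes_AM''$ are obtained by tensoring a finite bimodule with $A$ over $A\otimes A^{\rm op}$.

(2) The module $A^\vee\otimes_AB_{-2}$ is the value of a plane with one marked point and one hole. Cut along an arc that has both ends on the hole and encloses the marked point. One piece is an annulus of index $0$. The other is a disk containing the marked point. Excision gives
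$$A^\vee\otimes_AB_{-2}\simeq B_0\otimes_AA^\vee .$$
This is an equivalence of $(B_0,A)$-bimodules, where $A$ acts through an interval of the hole lying in the disk piece.

On the right, $A^\vee$ is a bimodule through two disjoint boundary intervals. Up to automorphisms of $A$ coming from the framings, it is therefore the linear dual of the regular bimodule. This is the Serre bimodule, which is invertible since $A$ is smooth and proper. Tensoring with its inverse $A^!$ shows that $M=B_{-2}\otimes_AA^!$ works.

(3) Since $A$ is smooth, finite modules are perfect, hence dualizable in the monoidal category of $A$-modules. The unit generates the perfect modules, so the thick subcategory generated by $Y$ is a two-sided ideal among them. It contains the monoidal dual $Y^*$, which is a retract of $Y^*\otimes Y\otimes Y^*$. Therefore $X\otimes Y^*\simeq0$, and $\mathrm{Hom}_A(Y,X)\simeq\mathrm{Hom}_A(A,X\otimes Y^*)\simeq0$. ∎

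### 2.3. The Gerstenhaber model

Let $P$ be a cell Gerstenhaber algebra, with odd symmetric bracket $\{-,-\}$. Forgetting the differential, $P=\mathrm{Sym}(V)$, where $\Pi V$ is the free Lie algebra on the cells. Ordering Lie monomials by their multisets of cells shows that $P$ is also a cell commutative algebra. In particular the Lie algebroid $L=\Pi\Omega^1_P$ is a semifree $P$-module.

**Definition 2.3.1.** A *$P$-module of index $j$* is a dg module over the commutative algebra $P$, together with an action $a\mapsto h_a$ of the dg Lie algebra $\Pi P$, such that
$$[h_a,b]=\{a,b\},\qquad h_{ab}=a\,h_b+b\,h_a+j\{a,b\}.\tag{2.3.1}$$
These are the left modules over a dg algebra $U_j$. We write $U=U_0$.

The tensor product over $P$ of modules of indices $i$ and $j$ has index $i+j$, with $h_a$ acting by the Leibniz rule.

**Lemma 2.3.2.**

1. *$U_j$ has an exhaustive increasing filtration with associated graded $\mathrm{Sym}_P(L)$.*
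2. *There is an isomorphism $U_j^{\rm op}\cong U_{2-j}$ that is the identity on $P$.*
3. *For a $U$-module $M$ and a $P$-module $Y$, we have $U\otimes_P(M\otimes_PY)\simeq M\otimes_P(U\otimes_PY)$.*

*Proof.* The algebra $U$ is the enveloping algebra of $L$, so (1) for $j=0$ is the Poincaré–Birkhoff–Witt theorem. Forget the differential, and let $\Delta$ be the Chevalley–Eilenberg operator on $\mathrm{Sym}(V)$. It is a derivation of the bracket, and $\Delta(ab)=a\Delta b+b\Delta a+\{a,b\}$. Hence $h_a\mapsto h_a+j\Delta a$ is a filtered isomorphism $U_j\cong U$ of graded algebras. This proves (1) in general.

For (2), send $h_a$ to $-h_a$. Moving $a$ and $b$ past $h_b$ and $h_a$ in (2.3.1) contributes $2\{a,b\}$.

For (3), the $U$-linear extension of $m\otimes y\mapsto m\otimes1\otimes y$ is an equivalence on associated gradeds. ∎

We fix a Drinfeld associator over $\mathbb Q$. By Tamarkin's formality theorem [Tam], it attaches to each $\mathbb E_2$-algebra $A$ a cell Gerstenhaber algebra $P$ with the same cohomology ring. We need this correspondence for marked planes. The treatment of twists below follows Ševera's argument for framed disks [Še].

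**Proposition 2.3.3.** *For every even $j$ there is an equivalence $\mathsf{Mod}_{B_j}\simeq\mathsf{Mod}_{U_j}$ that preserves underlying complexes. These equivalences carry $B_j$ to $U_j$, the module $A$ to $P$, and $\otimes_A$ to $\otimes_P$.*

*Proof.* Fix even $i$ and $j$. Let $\mathcal O$ be the four-colored operad whose algebras consist of an $\mathbb E_2$-algebra $A$, modules $M',M'',M$ of indices $i,j,i+j$, and a module map $M'\otimes_AM''\to M$. The space of operations with $r\le2$ module inputs and $m$ algebra inputs is equivalent to the configuration space of $m$ points in a plane with $r$ fixed punctures.

These spaces are aspherical. For $r\le1$ they are modeled by the groupoid $\mathrm{PaB}(r+m)$ of parenthesized braids. For $r=2$ they are modeled by the subgroupoid in which the two marked strands keep their order and have linking number zero.

Composition is cabling, with one correction. A disk that goes around a marked point $a$ of index $j_a$ turns $j_a$ times. So when an unmarked strand $s$ is cabled, the cable receives $\sum_aj_a\,\mathrm{lk}(a,s)$ full twists. This number is an integer because the indices are even.

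Let $\mathfrak t_{r+m}$ be the Drinfeld–Kohno Lie algebra, with generators $t_{ab}$ of weight one. For $r=2$, replace it by the ideal on which the coefficient of $t_{12}$ vanishes. Correct its cabling maps at an unmarked strand $s$ by setting, for marked $a$,
$$t_{as}\longmapsto\sum_{s'}t_{as'}+j_a\sum_{s'<s''}t_{s's''},\tag{2.3.2}$$
where $s'$ and $s''$ run over the cable. The last sum commutes with the image of the ordinary cabling map. So the corrected maps are Lie homomorphisms, and they preserve weights.

The associator gives maps $\mathrm{PaB}(r+m)\to\exp\hat{\mathfrak t}_{r+m}$ that commute with ordinary cabling. They send the full twist of a cable to $\exp\sum t_{s's''}$. They send a braid to an element whose logarithm has coefficient $\mathrm{lk}(a,s)$ on $t_{as}$. Hence they also commute with the corrected cabling.

Tamarkin's zigzag joins chains on these groupoids to their homology. It passes through the bar and Chevalley–Eilenberg complexes of $\mathfrak t_{r+m}$, and ends with the inclusion of the cycles whose degree equals their weight. Each step is natural for the maps just described. For $r=2$ each step is still a quasi-isomorphism, because the pure braid group and $\mathfrak t_{2+m}$ are the products of our group and Lie algebra with their centers. Thus $C_*(\mathcal O)\simeq H_*(\mathcal O)$.

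It remains to identify $H_*(\mathcal O)$. Let $\mathcal O'$ be the operad for a Gerstenhaber algebra $P$, modules of indices $i,j,i+j$, and a module map $M'\otimes_PM''\to M$. By (2.3.2), its defining relations hold in $H_*(\mathcal O)$, so there is a map $\mathcal O'\to H_*(\mathcal O)$.

By Lemma 2.3.2(1) for free $P$, the spaces of operations of $\mathcal O'$ have dimension $(r+m)!/r!$. So do those of $H_*(\mathcal O)$. For $i=j=0$ the map is injective, by the standard basis of the Gerstenhaber operad, and hence bijective. For $r\geq1$, the operations are then spanned by composites in which algebra inputs act on the modules one at a time. These composites involve no cabling of unmarked strands, so they do not depend on $i$ and $j$. The map is therefore always surjective, and hence an isomorphism.

Restricting to the algebra color and one module color gives the equivalences of the statement. Each depends only on the index of that color. On both sides the tensor product is given by the left adjoint to forgetting $M$, so it is preserved. ∎

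## 3. Dualizability and invertibility of $\mathbb E_2$-algebras

This section proves the following precise form of Theorem B for $n=2$.

**Theorem 3.0.1.** *For a $\mathbb Z/2$-graded $\mathbb E_2$-algebra $A$ over $k$ the following are equivalent.*

1. *$A$ is 3-dualizable.*
2. *$A$ is smooth and proper.*
3. *$A$ is a finite product of algebras $A_W$.*

*Moreover, $A$ is invertible if and only if $A\simeq A_W$ for some $W$.*

In Sections 3.1–3.4, $A$ is smooth, proper and local, and $P$ is its Gerstenhaber model.

### 3.1. The growth argument

We use the following case of Mathew's theorems on residue fields and nilpotence for rational $\mathbb E_\infty$-rings.

**Theorem 3.1.1** ([Ma]). *Let $P$ be a finite commutative dg algebra with local cohomology ring. Then $P$ admits an $\mathbb E_\infty$-augmentation $P\to k$ such that $k\otimes_PS\not\simeq0$ for every nonzero commutative $P$-algebra $S$.*

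It follows that any two nonzero commutative $P$-algebras have nonzero tensor product. So the conclusion holds for every augmentation.

Since our $P$ is a cell commutative algebra, we can choose a strict augmentation $\varepsilon\colon P\to k$. It need not respect the bracket. Put
$$\mathfrak m=\ker\varepsilon,\qquad\omega=k\otimes_P-,\qquad T=H(\mathfrak m/\mathfrak m^2),\qquad\pi(a,b)=\varepsilon\{a,b\}.$$
We shift the generators so that $V\subset\mathfrak m$. The form $\pi$ on $T$ is odd and symmetric, so it amounts to a pairing between $T_{\rm ev}$ and $T_{\rm odd}$.

**Lemma 3.1.2.** *If $M$ is a finite module of even index, then $\omega(M)$ is finite.*

*Proof.* Proposition 2.3.3 and Lemma 2.2.2(1) give $|M^{\otimes_Pr}|\le(c|M|)^r$. The symmetric group $\Sigma_r$ acts on the $P$-module $M^{\otimes_Pr}$.

The group $\Sigma_r$ has at most $2^r$ irreducible representations, and the squares of their dimensions add up to $r!$. For large $r$, one of them therefore has dimension greater than $(c|M|)^r$. The corresponding Schur functor kills $M$. Since $\omega$ is symmetric monoidal, it also kills $\omega(M)$. No Schur functor kills an infinite-dimensional super vector space. ∎

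**Proposition 3.1.3.** *The complex $N=k\otimes_PU\otimes_Pk$ is finite and nonzero.*

*Proof.* Let $C=U\otimes_Pk$. This is a module of index $0$, and $N=\omega(C)$. By Lemma 2.3.2(2), its underlying complex is $\omega(U_2)$. Since $U_2\simeq B_2$ is finite, Lemma 3.1.2 shows that $C$ is finite. A second application shows that $N$ is finite.

The left $P$-module $U$ has $P$ as a retract, so $\omega(U)\not\simeq0$. By Lemma 2.2.2(2) and Proposition 2.3.3, $U$ is a tensor product over $P$ with one factor of index $2$. So $\omega$ is nonzero on some $U_2$-module. As $U_2$ generates these modules under colimits, $C\simeq\omega(U_2)$ is nonzero.

Finally, Lemma 2.3.2(3) with $M=C$ and $Y=k$ gives $C\otimes_PC\simeq N\otimes C$. The left side is nonzero by Lemma 2.2.2(3). Hence $N\not\simeq0$. ∎

### 3.2. The Lie-theoretic argument

**Construction 3.2.1.** Factor $\varepsilon$ as $P\to Q\xrightarrow{\sim}k$, with $Q$ a cell commutative $P$-algebra. Put
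$$O=Q\otimes_PQ,\qquad\mathfrak g=\mathrm{Der}_P(Q,Q),$$
and let $\mathfrak g$ act on the first factor of $O$.

The algebra $H(O)=\mathrm{Tor}^P(k,k)$ is the homology of a bar construction, so it is a conilpotent commutative Hopf algebra. It is thus the algebra of functions $k[G]$ on a prounipotent group $G$. In particular it is free as a commutative algebra. For every $P$-module $Y$, the space $H(Q\otimes_PY)$ is a $k[G]$-comodule, and $H(\mathrm{End}_PQ)=k[G]^\vee$ acts through the coaction.

It follows that $H\mathfrak g$ acts on $k[G]$ by invariant vector fields. Moreover $\mathfrak g\simeq\mathrm{Der}_P(Q,k)$ is the tangent complex of $O$ at the identity. Hence $H\mathfrak g=\mathrm{Lie}(G)$. The complex $\mathrm{Der}_k(Q,Q)$ is acyclic, so we also have $H\mathfrak g\cong\Pi T^\vee$.

Let
$$\mathfrak d=(Q\otimes_PL)\times_{\mathrm{Der}_k(P,Q)}\mathrm{Der}_k(Q,Q)$$
be the inverse image of the Lie algebroid $L$. We regard it as a dg Lie algebra over $k$. It acts on $Q\otimes_PM$ for every $U$-module $M$. There is an exact sequence of $\mathfrak g$-modules
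$$0\to\mathfrak g\to\mathfrak d\to Q\otimes_PL\to0 .$$
Its connecting map is the anchor at $\varepsilon$, which is $\pi\colon T\to T^\vee$. Let
$$\mathfrak k=\ker(H\mathfrak g\to H\mathfrak d)$$
be the image of this map. It is an equivariant image of the comodule $H(Q\otimes_PL)$. So $\mathfrak k$ is a union of finite-dimensional ideals of $\mathrm{Lie}(G)$.

**Lemma 3.2.2.** *If $\mathfrak k$ is infinite-dimensional, then $H_*(\mathfrak k,k[G])=0$. If it is finite-dimensional, with group $K$, then this homology lies in a single homological degree and is isomorphic to $k[G/K]$ up to parity.*

*Proof.* Over any finite-dimensional closed subgroup, $k[G]$ is an injective comodule, and hence cofree. For the second claim it therefore suffices to show that $H_*(\mathfrak k,k[K])$ is one-dimensional. If $\mathfrak k$ is an even line, this is the homology of $\partial_t$ on $k[t]$. If it is an odd line, the module is free of rank one. The general case follows from the Hochschild–Serre spectral sequence along a central series.

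Now let $\mathfrak k$ be infinite-dimensional, and let $\gamma$ be a Chevalley–Eilenberg cycle. It involves only a finite-dimensional ideal $\mathfrak k_0$ and functions on a finite-dimensional quotient $G/G'$. After shrinking $G'$, we may assume that $\mathfrak k_0\cap\mathrm{Lie}(G')=0$.

The ideal $\mathfrak k\cap\mathrm{Lie}(G')$ is nonzero and is a locally nilpotent module. So it contains a nonzero homogeneous central element $z$. By cofreeness over $\mathfrak k_0\oplus kz$, there is a function $t$ with $\mathfrak k_0\,t=0$ and $z\,t=1$. Then $t\gamma$ is a cycle and $z\cdot(t\gamma)=\gamma$. A Lie algebra acts trivially on its own homology, so $\gamma$ is a boundary. ∎

**Proposition 3.2.3.** *The space $T$ is finite-dimensional, and $\pi\colon T_{\rm ev}\to T_{\rm odd}^\vee$ is surjective.*

*Proof.* We model $N$ by the $\mathfrak d$-module $Q\otimes_PU\otimes_PQ$. It contains $O$ as a $\mathfrak g$-submodule. Writing $\mathcal U$ for enveloping algebras over $k$, we obtain a map
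$$\mathcal U\mathfrak d\otimes_{\mathcal U\mathfrak g}O\longrightarrow N.$$
On associated gradeds for the Poincaré–Birkhoff–Witt filtrations, it becomes
$$\mathrm{Sym}_k(Q\otimes_PL)\otimes_kO\longrightarrow\mathrm{Sym}_Q(Q\otimes_PL)\otimes_QO.$$
This is a quasi-isomorphism, because $k\to Q$ is one and $L$ is semifree. The same filtration shows that the tensor product over $\mathcal U\mathfrak g$ is derived.

Enveloping algebras commute with cohomology, and $\mathcal U(H\mathfrak d)$ is free over $\mathcal U(H\mathfrak g/\mathfrak k)$. So the convergent bar spectral sequence reads
$$E^2=\mathcal U(H\mathfrak d)\otimes_{\mathcal U(H\mathfrak g/\mathfrak k)}H_*(\mathfrak k,k[G])\ \Longrightarrow\ H(N).$$
Since $N\not\simeq0$, Lemma 3.2.2 shows that $\mathfrak k$ is finite-dimensional. The spectral sequence then collapses. Since $N$ is finite, $k[G/K]$ is finite-dimensional, so $H\mathfrak g/\mathfrak k$ is finite-dimensional and purely odd. In view of $H\mathfrak g=\Pi T^\vee$, this is the assertion. ∎

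### 3.3. Completion

Let $\hat P=\lim P/\mathfrak m^r$. Since $\{\mathfrak m^r,\mathfrak m^s\}\subset\mathfrak m^{r+s-2}$, it is a Gerstenhaber algebra under $P$, and in particular a $U$-module.

Put $e=\dim T_{\rm ev}$ and $o=\dim T_{\rm odd}$. By Proposition 3.2.3, $e\ge o$. Homotopy transfer (see [Ko, §4]) gives a filtered quasi-isomorphism from $\hat P$ to a commutative dg algebra
$$\hat P_{\min}=k[[x_1,\dots,x_e]]\otimes\Lambda(\xi_1,\dots,\xi_o)$$
whose differential has no linear term. Let $f_j\in(x)^2$ be the class of $d\xi_j$ modulo the $\xi$'s, and put $J=k[[x]]/(f_1,\dots,f_o)$. The projection $\hat P_{\min}\to J$ is a map of dg algebras.

**Lemma 3.3.1.** *The ring $J$ is finite-dimensional.*

*Proof.* Suppose not. Then there is a local homomorphism $J\to k[[t]]$ that is nonzero on some $x_i$. We use it to regard $k[[t]]$ as a $P$-algebra. By Theorem 3.1.1, the algebra $S=k\otimes_Pk(\!(t)\!)$ is nonzero.

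Let $Y$ be a perfect $P$-module. Then $H(Y\otimes_PS)$ is free over $H(S)$, and its rank can be computed over either $k$ or $k(\!(t)\!)$. So the two fibers of $Y\otimes_Pk[[t]]$ have the same total Betti number, and its cohomology is torsion-free. Passing to filtered colimits, the same is true for $Y=k$. Hence every class in $\mathrm{Tor}^P(k,k)$ lifts to $\mathrm{Tor}^P(k,k[[t]])$.

Let $a$ be the least $t$-adic order of the images of the $x_i$. Modulo $t^{a+1}$, the map $P\to k[[t]]$ is $\varepsilon+t^a\theta$. Here $\theta$ is a closed derivation whose class in $T^\vee$ is nonzero. The obstruction to lifting a class of $\mathrm{Tor}^P(k,k)=k[G]$ modulo $t^{a+1}$ is the action of $\theta\in\mathrm{Lie}(G)$. That action is nonzero, which is a contradiction. ∎

**Proposition 3.3.2.** *The form $\pi$ is nondegenerate on $T$, and $J$ is a complete intersection. The maps $P\to\hat P\to J$ are quasi-isomorphisms.*

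*Proof.* Lemma 3.3.1 gives $o\ge e$, so $o=e$. Thus $\pi$ is nondegenerate and $f$ is a regular sequence.

The differential of $\hat P_{\min}$ is the Koszul differential of $f$, plus terms that raise the degree in the $\xi$'s. This perturbation is nilpotent, and the Koszul cohomology $J$ is even. Hence $\hat P\simeq J$.

The map $P\to J$ is an isomorphism on the cohomology of the cotangent complexes at $\varepsilon$. It is therefore an isomorphism on $\mathrm{Tor}(k,k)$. Since $J$ is a finite extension of copies of $k$, we obtain
$$J\otimes_PJ\simeq J\otimes_JJ=J.$$

Let $M$ be the fiber of $P\to\hat P$. It is a finite $U$-module, and we have just seen that $M\otimes_P\hat P\simeq0$. By Proposition 2.3.3 we get a fiber sequence $M\to A\to\hat P$ of finite $A$-modules with $M\otimes_A\hat P\simeq0$. It splits by Lemma 2.2.2(3). Since $A$ is local and $\hat P\not\simeq0$, we conclude that $M\simeq0$. ∎

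### 3.4. The Darboux form

**Proposition 3.4.1.** *There is a $W$ such that $A\simeq A_W$.*

*Proof.* Let $d_0$ be the linear part of the differential. Represent $T$ by $d_0$-cocycles in $V$. Then $V=T\oplus T^\perp$, where $T^\perp$ is an acyclic subcomplex.

The formal splitting theorem for Poisson brackets [We] gives
$$\hat P=E\,\hat\otimes\,E'.$$
Here $E=k[[x]]\otimes\Lambda(\xi)$ has the standard bracket, its generators have linear parts spanning $T$, and its Poisson commutant $E'$ is completed free on $T^\perp$. The usual order-by-order proof applies, because it straightens only finitely many Hamiltonian vector fields. We write $\mathfrak n$ and $\mathfrak n'$ for the maximal ideals of $E$ and $E'$.

The differential is a derivation of the bracket. By the formal Poincaré lemma, $d|_E=\{\Theta,-\}$ for a unique $\Theta\in\mathfrak n\,\hat\otimes\,E'$. It has order at least three, because $d_0T=0$.

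Suppose that the component of $\Theta$ in $\mathfrak n\,\hat\otimes\,\mathfrak n'$ has lowest term $\Theta_r$, of order $r$. The equation $d^2|_E=0$ says that $d\Theta\pm\frac12\{\Theta,\Theta\}$ lies in $E'$. The component of this element in $\mathfrak n\,\hat\otimes\,\mathfrak n'$ is $d_0\Theta_r$ plus terms of higher order. So $d_0\Theta_r=0$.

Since $T^\perp$ is acyclic, $\Theta_r=d_0\eta$ for some $\eta$ of order $r\geq3$. Conjugating $d$ by $\exp(\pm\{\eta,-\})$ removes $\Theta_r$. These corrections converge. In the limit $\Theta\in E$, so $E$ is a dg Gerstenhaber subalgebra of $\hat P$. Its inclusion is a filtered quasi-isomorphism.

Now expand $\Theta=W(x)+\Theta^{(2)}+\Theta^{(4)}+\cdots$ by degree in the $\xi$'s. The algebra $E$ is a minimal model of $\hat P$, so the Jacobian ring of $W$ is $J$. The element $\{\Theta,\Theta\}$ is odd and Poisson central, hence zero.

The first nonzero term $\Theta^{(2s)}$ is therefore a cycle for the Koszul differential $\{W,-\}$. It equals $\{W,\eta\}$ for some $\eta$ of degree $2s+1$ in the $\xi$'s, and we remove it as before. After finitely many steps $\Theta=W$. Thus $P\simeq\hat P\simeq P_W$. ∎

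### 3.5. Invertibility and proof of the theorem

**Proposition 3.5.1.** *Every $A_W$ is invertible in the Morita category of $\mathbb E_2$-algebras.*

*Proof.* Write $A=A_W$, and let $P\to P_W$ be a cell resolution. As a commutative algebra, $P$ is equivalent to the Jacobian ring $J$, which is an artinian complete intersection. So $T$ has basis $x_i,\xi_i$, the form $\pi$ is nondegenerate, $P\simeq\hat P$, and $\omega$ is conservative.

*Handles of index $0$ and $2$.* We claim that $U\to\mathrm{End}_k(P)$ is an equivalence. Applying $\omega$ gives the map $k\otimes_PU\to P^\vee$ sending $u$ to $\varepsilon\circ u$. It carries the $r$-th filtered piece into $(P/\mathfrak m^{r+1})^\vee$. On associated gradeds it is $\mathrm{Sym}^r(\pi)$, which is a quasi-isomorphism.

The map $\operatorname{colim}_r\,(P/\mathfrak m^r)^\vee\to P^\vee$ is also a quasi-isomorphism, because its dual is $P\to\hat P$. This proves the claim, and so $B_0\simeq\mathrm{End}_k(A)$. It follows that $A$ is a dualizable $B_0$-module and that $Z_2(A)=k$.

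*The handle of index $1$.* The following argument is in the spirit of [SP]. Regard $A$ as the value of a square. It is a bimodule over two copies of $A\otimes A^{\rm op}$, one for each pair of opposite sides.

Glue two squares along one such pair to form the standard annulus. Each square keeps one outer side and one inner side. Under $B_0\simeq A\otimes A^\vee$, the outer sides act on $A$ and the inner sides act on $A^\vee$. Up to automorphisms coming from the framings, the composite of the two square bimodules is thus the external product of the $A$-bimodules $A$ and $A^\vee$.

The ring $J$ is Frobenius, so $A^\vee$ is free of rank one on either side. Hence this composite is invertible. Gluing along the other pair of sides gives the same conclusion in the other order. So the square bimodule has a left and a right inverse.

It follows that $A$ is dualizable over $A^{(1)}$ and that $A^{(1)}\to Z_1(A)$ is an equivalence. All the conditions of Theorem 2.1.1 hold. ∎

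*Proof of Theorem 3.0.1.* Theorem 2.1.1 gives (1)⇒(2). By Remark 2.1.2, Proposition 3.4.1 gives (2)⇒(3), and Proposition 3.5.1 gives (3)⇒(1). A product of $r$ algebras $A_W$ has $Z_2=k^r$. So it is invertible exactly when $r=1$. ∎

## 4. Higher dimensions and integer gradings

In this section we deduce the remaining statements from Theorem 3.0.1.

### 4.1. The case $n\ge3$

**Corollary 4.1.1.** *Let $n\ge3$. A $\mathbb Z/2$-graded $\mathbb E_n$-algebra over $k$ is $(n+1)$-dualizable if and only if it is smooth and proper, if and only if it is a finite product of copies of $k$.*

*Proof.* By Theorem 2.1.1 and Remark 2.1.2, it suffices to show that a local, smooth and proper $\mathbb E_3$-algebra $A$ is $k$. Its underlying $\mathbb E_2$-algebra is some $A_W$, so $Z_2(A)=k$.

On the other hand, $A$ is an associative algebra in $\mathbb E_2$-algebras, and so acts on itself. By the universal property of the center [HA, §5.3.1], the evaluation map $Z_2(A)\to A$ has a section. Hence $A\simeq k$. ∎

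### 4.2. Integer gradings

From now on complexes are $\mathbb Z$-graded, with cohomological degrees.

**Proposition 4.2.1.** *A smooth and proper $\mathbb E_2$-algebra over a field of characteristic zero is étale.*

*Proof.* We may assume that the field $k$ is algebraically closed and that $A$ is local. Choose a $\mathbb Z$-graded cell Gerstenhaber model $P$. Its bracket has degree $-1$. Applying Proposition 3.3.2 to the $\mathbb Z/2$-graded reduction shows that $J=H(P)$ is a complete intersection concentrated in even degrees.

Choose a minimal presentation of the local ring $J$ by homogeneous generators $x_1,\dots,x_e$ and homogeneous relations $f_1,\dots,f_e\in(x)^2$. Let $a_i$ and $b_i$ be their degrees.

Choose cocycles in $P$ for the $x_i$, and null-homotopies for the $f_i$. They define a map to $P$ from the Koszul complex of $f$ over $k[x]$. It is a quasi-isomorphism on the factor supported at the origin. So $P$ has a $\mathbb Z$-graded augmentation, and the corresponding space $T$ has a basis in degrees $a_i$ and $b_i-1$. The form $\pi$ is nondegenerate of degree $-1$. After reordering, this gives
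$$b_i=2-a_i .$$

Suppose that $e>0$. Let $a$ be one of the degrees $a_i$, and set all variables of other degrees to zero. The quotient of $J$ is finite-dimensional, so some relation survives. Therefore
$$2-a_j=ma\quad\text{for some $j$ and some }m\ge2.\tag{4.2.1}$$

Let $a_-$ and $a_+$ be the least and greatest of the even integers $a_i$. Equation (4.2.1) excludes both $a_+\le0$ and $a_-\ge2$. So $a_-\le0$ and $a_+\ge2$. Applying (4.2.1) to $a_+$ and to $a_-$ gives
$$2-a_-\ge2a_+,\qquad2-a_+\le2a_-.$$
Hence $a_+\ge2-2a_-\ge4a_+-2$, that is, $a_+\le 2/3$. This contradicts $a_+\ge2$. So $e=0$ and $A\simeq k$. ∎

**Theorem 4.2.2.** *Let $R$ be a connective $\mathbb E_\infty$-algebra over $\mathbb Q$, and let $n\ge2$. An $\mathbb E_n$-algebra over $R$ is $(n+1)$-dualizable if and only if it is smooth and proper, if and only if it is finite étale.*

*Proof.* By Theorem 2.1.1, an $(n+1)$-dualizable algebra is smooth and proper.

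Let $A$ be smooth and proper. For each residue field $\kappa$ of $\pi_0R$, the algebra $A\otimes_R\kappa$ is étale by Proposition 4.2.1. In particular it lies in degree zero. So the perfect $R$-module $A$ is finitely generated projective. The commutative ring $\pi_0A$ is then finite projective over $\pi_0R$ with étale fibers. Hence $A$ is finite étale.

Conversely, a finite étale $\mathbb E_n$-algebra underlies an étale $\mathbb E_\infty$-algebra [HA, §7.5]. It is projective over $R$ and over $A\otimes_RA$. Moreover $A^{(i)}\simeq A$ for $i\ge2$. So it is $(n+1)$-dualizable by Theorem 2.1.1. ∎

**Corollary 4.2.3.** *For $R$ and $n$ as above, every invertible $\mathbb E_n$-algebra over $R$ is equivalent to $R$. Hence $\mathrm{Br}_n(R)=0$.*

*Proof.* An invertible algebra $A$ is $(n+1)$-dualizable, hence finite étale. Thus $A^{(n)}\simeq A$ and $Z_n(A)\simeq A$. By Theorem 2.1.1, the unit $R\to Z_n(A)$ is an equivalence. ∎
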